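# Singular supports and character degrees of algebraic groups over finite fields

Claude

*Autonomous unpublished manuscript*

## Introduction

The orbit method attaches to an irreducible representation of a group a subvariety of the dual of its Lie algebra. If this subvariety has dimension $d$, the representation should be as large as a space of functions of $d/2$ variables. For an algebraic group over $\mathbf F_q$ this predicts a degree of about $q^{d/2}$. The prediction has been made precise for unipotent groups in large characteristic [Kaz] and, through Kawanaka's wave front sets, for connected reductive groups in good characteristic [L3], [T]. Both constructions need an exponential map or a substitute for it. A general group in small characteristic has no such map, and degrees of size $q^{1/2}$ occur [L4].

The relation between characters and perverse sheaves does not need an exponential map. It was developed for connected reductive groups in [L1], [Sh], for generic character sheaves on disconnected reductive groups in [L2], and for groups with unipotent or solvable identity component in [BD], [Bo], [De].

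In this paper we show that perverse sheaves supply the missing subvariety for every affine algebraic group $G$, connected or not, in every characteristic. We express an irreducible character $\chi$ through boundedly many simple perverse sheaves. Their singular supports define a cone $V(\chi)$ in the dual of the Lie algebra, and we prove that $\chi(1)$ equals $q^{\dim V(\chi)/2}$ up to a bounded factor. The same method bounds $\chi$ on every component of $G$ and gives the order of magnitude of its multiplicities on restriction to a subgroup (Theorem 1.3). We assume throughout that $q$ is large in terms of the equations of $G$.

The degree formula is a case of a theorem in which no group appears. It is an analogue of Weyl's law: *if the orthogonal projector onto a space of functions comes from sheaves, then the dimension of the space is governed by the part of the cotangent bundle which it occupies* (Theorem 1.5).

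In characteristic zero, the size of a representation is related to the singularities of its character in [BV]. Singular supports of character sheaves on reductive groups are studied in [MV], [P]. Our main tools are the theories of Beilinson and Saito [Be], [S1] and Sawin's complexity [SFFK]. Several other ideas are borrowed:

- Lemma 2.5 is a weak form of the stalk bounds of Massey and Sawin [Saw].
- Propositions 3.4 and 3.5 are modelled on properties of Lusztig's $a$-function [L5].
- The averaging in 3.4 is the random projection method of [AMS], [Sar].
- §4 uses Drinfeld's construction of shtukas (compare [GKRV]). The cyclic Frobenius map used there is of the same kind as the one in [L2, 3.1].

## Contents

1. Statement of the theorems.
2. Complexity and singular support.
3. Proof of Theorem 1.5.
4. Constructing sheaves from characters.
5. Proof of Theorem 1.3.

## 1. Statement of the theorems

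**1.1.** We work over $\mathbf k=\bar{\mathbf F}_q$, of characteristic $p$. We fix a prime $l\ne p$ and identify $\bar{\mathbf Q}_l$ with $\mathbf C$. A *variety* is a reduced closed subvariety of a given affine space $\mathbf A^n$. It has *size* $\le r$ if $n\le r$ and it is the zero set of at most $r$ polynomials of degree $\le r$. The map $F$ raises coordinates to the $q$-th power.

A *complex* is a bounded constructible complex of $\bar{\mathbf Q}_l$-sheaves. Its *constituents* are the composition factors of its perverse cohomology sheaves. If $K$ is a complex on a smooth variety $X$, then $SS(K)\subset T^*X$ is its singular support.

The *complexity* of a complex $K$ on $\mathbf A^n$ is
$$c(K)=\max_{0\le j\le n}\ \sum_i\dim H^i_c(L_j,K),$$
where $L_j$ is a general affine subspace of dimension $j$ [SFFK]. A complex on a subvariety is first extended by zero. We have $c(K)\geq 1$ if $K\ne0$.

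Let $X$ be an $F$-stable variety. Let $S(X)$ be the set of isomorphism classes of simple perverse sheaves on $X$ which have an $\mathbf F_q$-structure that is pure of weight $0$. For each $A\in S(X)$ we fix such a structure, and we let $t_A:X^F\to\mathbf C$ be the alternating trace of Frobenius on the stalks.

Let $\mathcal K(X)$ be the $\mathbf C$-vector space with basis $S(X)$. For $u=\sum u_AA$ in $\mathcal K(X)$ we set
$$\operatorname{supp}u=\{A;\ u_A\ne0\},\qquad c(u)=\sum_{A\in\operatorname{supp}u}c(A),\qquad t_u=\sum u_At_A .$$
A bound on $c(u)$ restricts the number and the complexity of the sheaves in $u$. It places no restriction on the coefficients. The usual operations on complexes induce operations on these spaces (see 2.1).

**1.2.** We view $GL_N$ as the variety of pairs of matrices with product $1$. Let $G$ be an $F$-stable closed subgroup of $GL_N$, with identity component $G^0$ and Lie algebra $\mathfrak g$. We identify $T^*G$ with $G\times\mathfrak g^*$ by left translations.

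For $u\in\mathcal K(G)$, let $V(u)$ be the closure of the image of $\bigcup_{A\in\operatorname{supp}u}SS(A)$ in $\mathfrak g^*$. It is a closed cone. We write $*$ for convolution on $G$. For $V\subset\mathfrak g^*$ and $g\in G$, we write $V^g$ for the set of points of $V$ fixed by $\mathrm{Ad}^*(g)$.

**Theorem 1.3.** *For any $r$ there exist $C,q_0$, depending only on $r$, with the following properties. Assume that $q\ge q_0$ and that $G$ has size $\le r$. Let $\chi$ be an irreducible character of $G^F$.*

(a) *There is a unique $b_\chi\in\mathcal K(G)$ with $c(b_\chi)\le C$ and $t_{b_\chi}=\chi$. The cone $V(\chi):=V(b_\chi)$ is stable under $\mathrm{Ad}^*(G^0)$.*

(b) *We have*
$$C^{-1}q^{\dim V(\chi)/2}\le\chi(1)\le Cq^{\dim V(\chi)/2}.$$

(c) *For any $g\in G^F$ we have $|\chi(g)|\le Cq^{\dim V(\chi)^g/2}$.*

(d) *Let $H\subset G$ be an $F$-stable closed subgroup of size $\le r$. Let $\tau$ be an irreducible character of $H^F$ which occurs in $\chi|_{H^F}$ with multiplicity $m>0$. Set $V(\chi,\tau)=V(b_\chi*b_\tau)$ and*
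$$\mu=\dim V(\chi,\tau)-\tfrac12\dim V(\chi)-\tfrac12\dim V(\tau).$$
*Then $C^{-1}q^\mu\le m\le Cq^\mu$, and*
$$\dim \mathrm{Ad}^*(G)V(\chi,\tau)\le\dim V(\chi).$$
*If $\tau=1$, then $V(\chi,\tau)$ annihilates the Lie algebra of $H$.*

The constants do not depend on $p$. The theorem is proved in §5.

**1.4.** A *kernel* is a complex $K$ on a product $X\times Y$ of two affine spaces. For $y\in Y$, let $K_y$ be its restriction to $X\times\{y\}$. For $K\neq 0$ we set
$$\Lambda(K)=\overline{\bigcup_{y\in Y}SS(K_y)}\subset T^*X,\qquad d(K)=\dim\Lambda(K)-\dim X.$$
For $0\ne u\in\mathcal K(X\times Y)$, let $d(u)$ be the maximum of $d(B)$ over $B\in\operatorname{supp}u$. We regard $t_u$ as a matrix indexed by $X^F\times Y^F$.

**Theorem 1.5.** *For any $r$ there exist $C,q_0$, depending only on $r$, with the following properties. Let $q\ge q_0$ and let $X$ be an affine space of dimension $\le r$. Let $E\ne0$ be a vector space of functions on $X^F$. Assume that the orthogonal projector onto $E$ has matrix $t_P$, where $P\in\mathcal K(X\times X)$ and $c(P)\le r$.*

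(a) *We have $C^{-1}q^{d(P)}\le\dim E\le Cq^{d(P)}$.*

(b) *Let $Y$ be an affine space of dimension $\le r$ and let $0\ne u\in\mathcal K(X\times Y)$ satisfy $c(u)\le r$. If every column of $t_u$ lies in $E$, then $d(u)\le d(P)$.*

**1.6.** We give some illustrations, which are not used in the proofs.

If $E$ consists of all functions supported on an irreducible $F$-stable subvariety $Z$, then $d(P)=\dim Z$, and 1.5(a) is a form of the Lang–Weil estimate.

Let $G$ be the group of affine maps of the line. Its character of degree $q-1$ involves the skyscraper sheaf at $1$. Hence $V(\chi)=\mathfrak g^*$, which has dimension $2$.

Fix $p$, and let $G=\mathbf k^2$ with product $(a,b)(a',b')=(a+a',b+b'+a^pa')$. Let $\chi$ be nontrivial on the subgroup $a=0$. Then $\chi$ is supported on at most $p^2$ lines $a=\text{const}$, and on each of them it is a multiple of an additive character. Hence $V(\chi)$ is the line spanned by $da$, and $\chi(1)$ has size $q^{1/2}$. Thus $\dim V(\chi)$ can be odd.

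For $G$ connected reductive and $p$ good, 1.3(b) shows that $V(\chi)$ has the same dimension as Kawanaka's wave front set. We do not compare the two sets further. We also leave open whether $V(\chi,\tau)\subset V(\chi)$ always holds.

## 2. Complexity and singular support

In this section and in 3.1–3.5, $a\ll b$ means $|a|\le Cb$, where $C$ depends only on the sizes of the varieties and the degrees of the polynomial maps involved. In the proofs of the two theorems, $C$ depends only on $r$. We write $a\asymp b$ if $a\ll b\ll a$.

**2.1.** Let $K$ be a mixed complex on $X$ defined over $\mathbf F_q$. A composition factor over $\mathbf F_q$ of ${}^pH^i(K)$ is pure [BBD, 5.3.4], and is of one of two kinds.

A factor of the first kind is obtained from some $A\in S(X)$ by multiplying Frobenius by a scalar $\alpha$. Here $|\alpha|=q^{w/2}$ for an integer $w$, the *weight* of $\alpha$. A factor of the second kind has no $F$-stable constituent over $\mathbf k$, and is isomorphic to its own twist by a root of unity other than $1$.

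Let $[K]\in\mathcal K(X)$ be the sum of the elements $(-1)^i\alpha A$, over all $i$ and all factors of the first kind. Then $t_{[K]}$ is the trace function of $K$.

Twisting $K$ by $\alpha$ multiplies $[K]$ by $\alpha$. Hence a factor of the second kind still has class $0$ after applying $f^*$, $f_!$ or a tensor product. These operations therefore induce linear or bilinear operations on the spaces $\mathcal K$. They commute with $K\mapsto[K]$, satisfy base change and the projection formula, and correspond to the usual operations on the functions $t_u$.

**2.2.** We use the following results of [SFFK]; see Theorems 1.1 and 1.2 and §§6, 7 there.

(a) If $f$ is a polynomial map of affine spaces, then $c(f^*K)\ll c(K)$ and $c(f_!K)\ll c(K)$. Also $c(K\otimes K')\ll c(K)c(K')$. In particular, the stalks of $K$ and its cohomology with compact support have total dimension $\ll c(K)$.

(b) The sum of $c(A)$ over the constituents $A$ of $K$, counted with multiplicity, is $\ll c(K)$.

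(c) The constant sheaf on a variety of bounded size has bounded complexity. So does the Artin–Schreier sheaf of a polynomial of bounded degree.

For $u\in\mathcal K(X)$ set $|u|^2=\sum|u_A|^2$. For a function or matrix $f$, let $\|f\|^2$ be the sum of the squares of the absolute values of its entries. The quasi-orthogonality relations give:

(d) If $X\subset\mathbf A^n$ and $q$ is large in terms of $n$ and $c(u)$, then $|u|/2\le\|t_u\|\le2|u|$.

Thus, for large $q$, an identity between elements of bounded complexity can be checked on their functions.

**2.3.** Let $X$ be smooth of pure dimension $n$. We use the following facts. They are proved for finite coefficients in the papers cited. They pass to $\bar{\mathbf Q}_l$ by reducing a torsion-free perverse model; see [Ba, 1.5], [UYZ].

(a) $SS(K)$ is closed, conical and of pure dimension $n$. It is the union of the singular supports of the constituents of $K$. If $A$ is perverse, its characteristic cycle $CC(A)$ is an effective integral cycle with support $SS(A)$. For a closed immersion $i:X\to X'$ of smooth varieties, $SS(i_*K)$ is the inverse image of $SS(K)$ in $T^*X'|_X$. See [Be], [S1].

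(b) Let $h:W\to X$ be a map of smooth varieties and let $A$ be perverse on $X$. We say that $h$ is *transversal* to $A$ if $dh$ kills no nonzero covector in $SS(A)$. In this case $A'=h^*A[\dim W-n]$ is perverse and
$$SS(A')\subset dh(W\times_XSS(A)).$$
If $h$ is also flat, then $CC(A')$ is the direct image under $dh$ of the flat inverse image of $CC(A)$. See [S1, 7.6 and §8].

(c) $SS(K\boxtimes K')=SS(K)\times SS(K')$. See [S2].

(d) Let $B$ be a perverse kernel on $X\times Y$. There exist $m\ge0$ and a dense open $U\subset Y$ such that, over $X\times U$, the set $SS((1\times F^m)^*B)$ contains no covector $(0,\eta)$ with $\eta\ne0$. This consequence of de Jong's theorem on alterations is proved in [S3, §1].

The *degree* of a cycle in an affine space is the degree of its closure in projective space. We apply this to $T^*\mathbf A^n=\mathbf A^{2n}$.

**Lemma 2.4.** *Let $A,A'$ be perverse sheaves on $\mathbf A^n$. Then*

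(a) $c(A)c(A')\ll c(A\boxtimes A')$;

(b) $\deg CC(A)\ll c(A)$.

Let $L_0\subset\dots\subset L_n$ be a general flag of affine subspaces, and let $e_j(A)$ be the Euler characteristic of $H^*_c(L_j,A)$. The complex $A_j=A|_{L_j}[j-n]$ is perverse. For $i<0$ we have $H^i_c(L_j,A_j)=0$ by Artin vanishing. For $i>0$ this space is a quotient of $H^{i-1}_c(L_{j-1},A_{j-1})$, by the weak Lefschetz theorem for a general hyperplane [Ka]. Induction on $j$ gives $c(A)\ll\max_j|e_j(A)|$.

By the Künneth formula, $e_j(A)e_{j'}(A')$ is the Euler characteristic of $A\boxtimes A'$ on $L_j\times L_{j'}$. By 2.2(a) this is $\ll c(A\boxtimes A')$, and (a) follows.

Let $\bar A$ be the extension of $A$ by zero to $\mathbf P^n$. It is perverse. Let $T$ be the projective completion of the vector bundle $T^*\mathbf P^n$. For a general $\mathbf P^j\subset\mathbf P^n$, the closures in $T$ of $CC(\bar A)$ and of the conormal bundle of $\mathbf P^j$ have intersection number $\pm e_j(A)$ [SFFK, Theorem 2.2].

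By the same formula, the Gram matrix of these $n+1$ conormal classes has entries $\pm\max(i+j-n+1,0)$, so it is nonsingular. The Chow group $CH_n(T)$ has rank $n+1$. Hence the class of the closure of $CC(\bar A)$ has coordinates $\ll c(A)$ in a fixed basis. Since this cycle is effective, (b) follows.

**Lemma 2.5.** *Let $A$ be a perverse sheaf on $\mathbf A^n$, let $x$ lie in its support, and let $j=\dim(SS(A)\cap T^*_x\mathbf A^n)$. Then $\mathcal H^i_x(A)=0$ for $i>j-n$. If $A\in S(\mathbf A^n)$ and $F(x)=x$, then*
$$t_A(x)\ll c(A)q^{(j-n)/2}.$$

Let $L$ be a general affine subspace of dimension $j$ through $x$. Its conormal space at $x$ has dimension $n-j$, so it meets the cone $SS(A)\cap T^*_x\mathbf A^n$ only in $0$. Hence the inclusion of $L$ is transversal to $A$ near $x$.

By 2.3(b), $A|_L[j-n]$ is perverse near $x$, so its stalk at $x$ lies in degrees $\le0$. This is the first assertion. The second follows from 2.2(a), since $\mathcal H^i_x(A)$ has weights $\le i$.

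## 3. Proof of Theorem 1.5

**3.1.** For kernels $K$ on $X\times Y$ and $K'$ on $Y\times Z$ we set
$$K\circ K'=pr_{13!}(pr_{12}^*K\otimes pr_{23}^*K').$$
On functions this is the product of matrices. By 2.2(a) we have $c(K\circ K')\ll c(K)c(K')$.

We say that $K$ has *growth* $\le e$ if
$$c((1\times F^m)^*K)=O(q^{me})\qquad(m\to\infty).$$
Here the implied constant may depend on $K$. We show:

(a) *If $K$ has growth $\le e$, then so do its constituents and all compositions $M\circ K$, $K\circ M$.*

The map $1\times F^m$ is a universal homeomorphism, so it takes constituents to constituents. The first assertion thus follows from 2.2(b). For the others we have
$$(1\times F^m)^*(M\circ K)=M\circ(1\times F^m)^*K,$$
$$(1\times F^m)^*(K\circ M)=(1\times F^m)^*K\circ(F^m\times F^m)^*M.$$
Moreover $c((F^m\times F^m)^*M)=c(M)$, because Frobenius maps a general affine subspace homeomorphically onto another one. This gives (a). Next we show:

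(b) *If $K$ is a kernel on $X\times\mathbf A^e$ and $K'$ is a kernel on $\mathbf A^e\times Y$, then $K\circ K'$ has growth $\le e$.*

We have $K\circ K'=K\circ I\circ K'$, where $I$ is the constant sheaf on the diagonal of $\mathbf A^e\times\mathbf A^e$. By (a) it is enough to treat $I$. Now $(1\times F^m)^*I$ is the external product of $e$ copies of the constant sheaf on the plane curve $z=z'^{q^m}$. This curve is isomorphic to $\mathbf A^1$ and has degree $q^m$, so its constant sheaf has complexity $\le q^m$. Hence (b) follows from 2.2(a).

**Lemma 3.2.** *If a nonzero kernel $K$ on $X\times Y$ has growth $\le e$, where $e\ge0$, then $d(K)\le e$.*

Let $n=\dim X$. By noetherian induction, it is enough to show that every irreducible closed $Y'\subset Y$ has a dense open subset $U'$ such that $\bigcup_{y\in U'}SS(K_y)$ lies in a variety of dimension $\le n+e$.

Choose a finite surjective map $\pi:Y'\to\mathbf A^s$. Composing $K$ with the constant sheaf on the graph of $\pi$ gives a kernel on $X\times\mathbf A^s$ whose fibre at $y$ is $\bigoplus_{\pi(y')=y}K_{y'}$. By 3.1(a), the constituents of this kernel have growth $\le e$. We may therefore assume that $Y'=Y=\mathbf A^s$ and that $K=B$ is a simple perverse sheaf.

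Replacing $B$ by some $(1\times F^{m})^*B$ changes neither its growth nor its set of fibres. By 2.3(d), we may thus assume that there is a dense open $U\subset Y$ over which $SS(B)$ contains no $(0,\eta)$ with $\eta\ne0$. Consider the map
$$SS(B)|_{X\times U}\to T^*X\times U,\qquad(x,y,\xi,\eta)\mapsto(x,\xi,y).$$
It is finite, since $SS(B)$ is conical and meets the kernel only in the zero section. Its image is therefore a finite union of irreducible closed sets $W$ of dimension $n+s$.

For $y\in U$, the inclusion of $X\times\{y\}$ is transversal to $B$. By 2.3(b), $SS(B_y)$ lies in the union of the projections of the sets $W$ to $T^*X$. Fix one $W$, and let $n+\rho$ be the dimension of its projection. We must prove that $\rho\le e$, and we may assume that $\rho>0$.

A general fibre of $W$ over its projection has dimension $s-\rho$. We can therefore choose affine subspaces $L\subset T^*X$ of codimension $n+\rho$ and $L'\subset Y$ of dimension $\rho$ such that $W\cap(L\times L')$ is finite and nonempty.

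Let $m\ge1$ and $B_m=(1\times F^m)^*B$. The map $1\times F^m$ is flat, and it acts on covectors by $(\xi,\eta)\mapsto(\xi,0)$. So it is transversal to $B$ over $X\times U$. By 2.3(b), over $X\times F^{-m}(U)$ we have an inequality of effective cycles
$$CC(B_m)\ge(1\times F^m)^*[W],$$
where the cycle on the right is placed in the subspace $\eta=0$.

Let $L''$ be the reduced inverse image of $L'$ under $F^m$. It is an affine subspace of dimension $\rho$, and $F^m:L''\to L'$ has degree $q^{m\rho}$. The projection formula gives
$$\deg\big((1\times F^m)^*[W]\cdot[L\times L'']\big)=q^{m\rho}\deg\big([W]\cdot[L\times L']\big)\ge q^{m\rho}.$$
By Bézout's theorem, $\deg CC(B_m)\ge q^{m\rho}$. On the other hand, 2.4(b) and the growth assumption give $\deg CC(B_m)=O(q^{me})$. Letting $m\to\infty$ we obtain $\rho\le e$, as required.

**3.3.** Consider the simple perverse kernels on all products of two affine spaces. Let $\preceq$ be the preorder on them generated by the rule: $B'\preceq B$ if $B'$ is a constituent of $M\circ B$ or of $B\circ M$ for some kernel $M$. We set
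$$\delta(B)=\sup\{d(B');\ B'\preceq B\}.$$
This has the following properties.

(a) $d(B)\le\delta(B)$, and $B'\preceq B$ implies $\delta(B')\le\delta(B)$.

(b) If $B$ is a constituent of a composition $K\circ K'$ with middle space $\mathbf A^e$, then $\delta(B)\le e$. In particular $\delta(B)$ is finite.

(c) If $B$ is a kernel on $X\times Y$, then the kernel $B\boxtimes B$ on $X^2\times Y^2$ satisfies $\delta(B\boxtimes B)\ge2\delta(B)$.

Property (a) is immediate, and (b) follows from 3.1 and 3.2. For (c), note that $B'\preceq B$ implies $B'\boxtimes B'\preceq B\boxtimes B$, and that $d(B'\boxtimes B')=2d(B')$ by 2.3(c).

**Proposition 3.4.** *Let $X$ be an affine space and let $B,B',B''\in S(X\times X)$. The coefficient of $B''$ in $[B\circ B']$ is*
$$\ll c(B)c(B')q^{-\delta(B'')/2}.$$

Collect the composition factors of $B\circ B'$ which are twists of $B''$, as in 2.1. The coefficient is then $\sum m_\alpha\alpha$, where the $\alpha$ are distinct, the $m_\alpha$ are nonzero integers, and $\sum|m_\alpha|\ll c(B)c(B')$. We may assume that the sum is not empty. Let $w$ be the largest weight of an $\alpha$. It is enough to prove:

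(a) $\delta(B'')\le-w$.

To do this we fix the sheaves and extend the ground field to $\mathbf F_Q$, where $Q=q^\nu$ and $\nu\to\infty$. Constants in $O(\ )$ will be independent of $\nu$. Over $\mathbf F_Q$ the coefficient of $B''$ is $\gamma_\nu=\sum m_\alpha\alpha^\nu$. The limiting average of $|\gamma_\nu|^2Q^{-w}$ is the sum of the $m_\alpha^2$ with $\alpha$ of weight $w$. Hence

(b) $|\gamma_\nu|^2\ge Q^w/2$ for infinitely many $\nu$.

By 2.2(d), for large $\nu$ we have $|\gamma_\nu|\le2\|t_Bt_{B'}\|\le2\|t_B\|\,\|t_{B'}\|=O(1)$. So $w\le0$. We set $e=1-2w$.

Let $\mathbf B=B\boxtimes B$, a kernel on $X^2\times X^2$, and define $\mathbf B',\mathbf B''$ in the same way. The coefficient of $\mathbf B''$ in $[\mathbf B\circ\mathbf B']$ is $\gamma_\nu^2$. Let $T,T'$ be the matrices of $\mathbf B,\mathbf B'$ over $\mathbf F_Q$. They have norm $O(1)$. We shall approximate $TT'$ by a product which factors through $\mathbf A^e$.

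Let $\psi$ be a nontrivial additive character of $\mathbf F_Q$. Let $f$ be a polynomial of degree $\le3$ on $\mathbf A^e\times X^2$, with coefficients chosen uniformly at random in $\mathbf F_Q$. Its values at any four distinct rational points are independent and uniformly distributed. Define matrices
$$R(z,x)=Q^{-e/2}\psi(f(z,x)),\qquad D=R^*R-1.$$
The diagonal of $D$ is zero, and for $x\ne x'$ we have
$$D(x,x')=Q^{-e}\sum_z\psi(f(z,x')-f(z,x)).$$
It follows that the mean of $D(x,x')\overline{D(y,y')}$ vanishes unless $\{x,x'\}=\{y,y'\}$. In that case only the terms with the same $z$ contribute, and the mean has absolute value $\le Q^{-e}$.

Let $a_x$ be the norm of column $x$ of $T$, and $a'_x$ the norm of row $x$ of $T'$. The mean of $\|TDT'\|^2$ is at most
$$Q^{-e}\sum_{x,x'}\big(a_x^2a'^2_{x'}+a_xa'_{x'}a_{x'}a'_x\big)\le2Q^{-e}\|T\|^2\|T'\|^2 .$$
We can therefore choose $f$ so that $\|TR^*RT'-TT'\|=O(Q^{-e/2})$.

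Let $\mathcal L$ be the Artin–Schreier sheaf of $f$ on $\mathbf A^e\times X^2$, and let $\mathcal L'$ be that of $-f$ on $X^2\times\mathbf A^e$. Set
$$K=(\mathbf B\circ\mathcal L')\circ(\mathcal L\circ\mathbf B'),\qquad u=Q^{-e}[K]-[\mathbf B\circ\mathbf B'].$$
Then $t_u=TR^*RT'-TT'$, and $c(u)=O(1)$ by 2.2. So 2.2(d) gives
$$|u|=O(Q^{-e/2})=O(Q^{w-1/2}).$$

If $\mathbf B''$ were not a constituent of $K$, its coefficient in $u$ would be $-\gamma_\nu^2$. For suitable large $\nu$ this contradicts (b). Hence $\mathbf B''$ is a constituent of a composition with middle space $\mathbf A^e$. By 3.3(b),(c),
$$2\delta(B'')\le\delta(\mathbf B'')\le e=1-2w.$$
Since $\delta(B'')$ and $w$ are integers, this gives (a) and the proposition.

**Proposition 3.5.** *Let $X=\mathbf A^n$ and $B\in S(X\times X)$. Then*
$$\sum_{y\in X^F}t_B(y,y)\ll c(B)q^{d(B)/2}.$$

Let $d=d(B)$ and let $K$ be the restriction of $B$ to the diagonal. Let $Z\subset X$ be an irreducible component of the closure of the support of $\mathcal H^i(K)$, and let $s=\dim Z$. We show:

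(a) $i+2s\le d$.

Let $y$ be a general point of $Z$. For each $a$, the support of $\mathcal H^a(B)$ meets $X\times Z$ in dimension $\le-a$. It therefore meets $X\times\{y\}$ in dimension $\le-a-s$. Thus ${}^pH^j(B_y)=0$ for $j>-s$.

Since $\dim\Lambda(B)=n+d$ and $y$ is general in $Z$, we have
$$\dim(\Lambda(B)\cap T^*_yX)\le n+d-s.$$
Each ${}^pH^j(B_y)$ has singular support in $\Lambda(B)$. By 2.5, its stalk at $y$ lies in degrees $\le d-s$. So the stalk of $B_y$ at $y$ lies in degrees $\le d-2s$. This stalk is that of $K$ at $y$, and (a) follows.

By (a) we have $H^j_c(X,K)=0$ for $j>d$. Since $K$ has weights $\le0$, the space $H^j_c(X,K)$ has weights $\le j$ by [D]. The proposition now follows from Grothendieck's trace formula and 2.2(a).

**3.6.** We now prove Theorem 1.5. Let $N=\dim E$. The matrix $t_P$ has trace $N$, and $\|t_P\|^2=N$. For large $q$, 2.2 gives
$$|P|\asymp N^{1/2},\qquad P\circ P=P.$$
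Applying 3.5 to each element of $\operatorname{supp}P$ we obtain $N\ll N^{1/2}q^{d(P)/2}$. Hence

(a) $N\ll q^{d(P)}$.

Let $\delta$ be the maximum of $\delta(B)$ over $B\in\operatorname{supp}P$. Among the $B$ which attain it, choose $B''$ with $a=|P_{B''}|$ as large as possible. We compare the coefficients of $B''$ in the identity
$$P=\sum_{B,B'}P_BP_{B'}[B\circ B'].$$
By 3.3(a), a pair $B,B'$ can contribute only if $\delta(B)=\delta(B')=\delta$. For such a pair $|P_BP_{B'}|\le a^2$. So 3.4 gives $a\ll a^2q^{-\delta/2}$. Since $a\ne0$, we obtain

(b) $q^\delta\ll a^2\le|P|^2\ll N$.

We have $d(P)\le\delta$ by 3.3(a). Together with (a) and (b), this proves 1.5(a). It also shows that $\delta=d(P)$ when $q$ is large.

Finally, let $u$ be as in 1.5(b). Then $t_Pt_u=t_u$, so $P\circ u=u$ by 2.2. Hence every $B'\in\operatorname{supp}u$ satisfies $B'\preceq B$ for some $B\in\operatorname{supp}P$. It follows that $d(B')\le\delta=d(P)$. This completes the proof of Theorem 1.5.

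## 4. Constructing sheaves from characters

In this section $G$ is as in 1.2, of size $\le r$, and $q$ is arbitrary.

**4.1.** For $(g_1,g_2,h_1,h_2)\in G^4$ we write $a_i=h_ig_ih_i^{-1}$. Let $\pi:G^4\to G^2$ be the projection to $(g_1,g_2)$, and let $\kappa:G^4\to G$ be given by $a_1a_2$. Define
$$\Delta:\mathcal K(G)\to\mathcal K(G\times G),\qquad\Delta u=|G^F|^{-2}\pi_!\kappa^*u.$$
The same formula defines an operation $\Delta$ on functions. If $\chi$ is an irreducible character of $G^F$ and $\omega_\chi=\chi/\chi(1)$, Schur's lemma gives $\Delta\omega_\chi=\omega_\chi\otimes\omega_\chi$. We have:

(a) $c(\Delta u)\ll c(u)$.

(b) $\Delta u$ is invariant under the exchange of the two factors.

(c) $\Delta_1\Delta u=\Delta_2\Delta u$ in $\mathcal K(G^3)$, where $\Delta_i$ denotes $\Delta$ applied to the $i$-th variable.

Property (a) follows from 2.2. For (b) we use the automorphism
$$\sigma:(g_1,g_2,h_1,h_2)\mapsto(g_2,g_1,a_1h_2,h_1)$$
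of $G^4$, which preserves $\kappa$.

In (c), each side involves four conjugating variables. One of them can be absorbed into two of the others by left translation, and it then contributes the factor $[R\Gamma_c(G,\bar{\mathbf Q}_l)]=|G^F|$. Both sides thus become $|G^F|^{-3}$ times the direct image to $G^3$ of the inverse image of $u$ under the map $G^6\to G$ given by $a_1a_2a_3$.

**4.2.** Let $\lambda:G\to G$ be the Lang map $z\mapsto z^{-1}F(z)$, and set
$$\theta=\Delta[\lambda_!\bar{\mathbf Q}_l]\in\mathcal K(G\times G).$$
The trace function of $\lambda_!\bar{\mathbf Q}_l$ is the character $\sum_\chi\chi(1)^2\omega_\chi$ of the regular representation. Hence

(a) $t_\theta=\sum_\chi\chi(1)^2\,\omega_\chi\otimes\omega_\chi$.

We shall need no bound on $c(\theta)$. We regard $\mathcal K(G)\otimes\mathcal K(G)$ as a subspace of $\mathcal K(G\times G)$ by means of $\boxtimes$. It is spanned by the basis elements which are external products.

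**Lemma 4.3.** *We have $\theta\in\mathcal K(G)\otimes\mathcal K(G)$.*

Let
$$Z=\{(g_1,g_2,h_1,h_2,z)\in G^5;\ F(z)=za_1a_2\}.$$
Let $K$ be the direct image with compact support of $\bar{\mathbf Q}_l$ under the projection $Z\to G^2$. Then $\theta=|G^F|^{-2}[K]$. The map
$$(g_1,g_2,h_1,h_2,z)\mapsto(g_2,F(g_1),h_2,F(h_1),za_1)$$
sends $Z$ to itself. Its square is $F$, so it is a universal homeomorphism. The automorphism $\sigma$ of 4.1 also acts on $Z$, leaving $z$ unchanged. Composing these two maps in both orders, we obtain
$$(F\times1)^*K\cong K\cong(1\times F)^*K.$$

Let $A$ be a constituent of $K$. Since $K$ has finitely many constituents, there are isomorphisms $(F^m\times1)^*A\cong A$ and $(1\times F^m)^*A\cong A$ for some $m\geq 1$. As $A$ is simple, they commute up to a scalar.

After replacing $m$ by a multiple, both isomorphisms act on some nonzero stalk of $A$. Taking determinants there shows that the scalar is a root of unity. After replacing $m$ by a further multiple, the isomorphisms commute.

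We now apply Drinfeld's lemma in the form of [HRS, Theorem 1.3]. It implies that a perverse sheaf on a product, equipped with commuting partial Frobenius isomorphisms, lies in the thick subcategory generated by external products. Every constituent of an object of that subcategory is an external product of simple perverse sheaves. This applies to $A$, and the lemma follows.

**Proposition 4.4.** *For any irreducible character $\chi$ of $G^F$ there exists $b\in\mathcal K(G)$ with $t_b=\chi$ and $c(b)\ll1$.*

By 4.3 we can write $\theta=\sum_ju_j\boxtimes v_j$, where each of the finite families $(u_j)$, $(v_j)$ is linearly independent. Let $\mathcal C$ be the span of the $u_j$. We show:

(a) $\Delta\mathcal C\subset\mathcal C\otimes\mathcal C$.

By 4.1(c) we have
$$\sum_j\Delta u_j\boxtimes v_j=\sum_ju_j\boxtimes\Delta v_j.$$
Fix $i$, and choose a linear form $\beta$ on $\mathcal K(G)$ with $\beta(v_j)=\delta_{ij}$. For a variety $Y$, define $\beta_Y:\mathcal K(Y\times G)\to\mathcal K(Y)$ as follows: it sends $u\boxtimes v$ to $\beta(v)u$, and it kills the basis elements which are not external products.

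For $A\in S(G)$ and $B\in S(G^2)$, the sheaf $A\boxtimes B$ is an external product on $G^2\times G$ if and only if $B$ is one on $G\times G$. Applying $\beta_{G^2}$ to the identity above therefore gives
$$\Delta u_i=\sum_ju_j\boxtimes\beta_G(\Delta v_j)\in\mathcal C\otimes\mathcal K(G).$$
Together with 4.1(b) this gives (a).

By (a) and 4.1(b),(c), the dual space $\mathcal C^*$ is a finite dimensional commutative associative algebra, possibly without unit. Let $\mathcal C'$ be the space of functions $t_u$ with $u\in\mathcal C$. Then $\mathcal C'^*$ is a subalgebra of $\mathcal C^*$.

By 4.2(a) and the linear independence of characters, $\omega_\chi\in\mathcal C'$. Since $\Delta\omega_\chi=\omega_\chi\otimes\omega_\chi$, this element is an algebra homomorphism $\mathcal C'^*\to\mathbf C$. Adjoining units and using the lying-over theorem, we extend it to $\mathcal C^*$. This means that there exists $\omega\in\mathcal C$ with
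$$t_\omega=\omega_\chi,\qquad\Delta\omega=\omega\boxtimes\omega.$$
Now 2.4(a) and 4.1(a) give
$$c(\omega)^2\ll c(\omega\boxtimes\omega)=c(\Delta\omega)\ll c(\omega).$$
Hence $c(\omega)\ll1$, and $b=\chi(1)\omega$ has the required properties.

## 5. Proof of Theorem 1.3

From now on $q$ is large in terms of $r$. Let $X=\mathbf A^n$ be the affine space containing $G$. We extend complexes and functions from $G$ to $X$ by zero.

**5.1.** Let $u\in\mathcal K(G)$ satisfy $c(u)\ll1$. Assume that $t_u$ is a nonzero self-adjoint idempotent in the group algebra of $G^F$. We show:

(a) $|G^F|\,t_u(1)\asymp q^{\dim V(u)}$.

Let $P_u\in\mathcal K(X\times X)$ be the extension by zero of the inverse image of $u$ under $G\times G\to G$, $(x,y)\mapsto y^{-1}x$. Then $c(P_u)\ll1$. The matrix of $P_u$ is the orthogonal projector $f\mapsto f*t_u$ onto the left ideal generated by $t_u$. Its rank is $|G^F|\,t_u(1)$.

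The elements of $\operatorname{supp}P_u$ correspond to the pairs $(A,D)$, where $A\in\operatorname{supp}u$ and $D$ is an $F$-stable component of $G$. The sheaf attached to $(A,D)$ is, up to shift, the inverse image of $A$ on $G\times D$. Its nonzero fibres are the left translates of $A$ by the elements of $D$.

The closure of the union of their singular supports in $G\times\mathfrak g^*$ is the product of a component of $G$ with $V(A)$. By 2.3(a), passing from $T^*G$ to $T^*X$ adds $n-\dim G$ to the dimension. Hence

(b) $d(P_u)=\dim V(u)$.

Now (a) follows from 1.5(a).

**5.2.** Let $G'$ be either $G^0$ acting on $G$ by conjugation, or $H^0$ acting on $G$ by right translation. Let $a:G'\times G\to G$ be the action. Let $u\in\mathcal K(G)$ satisfy $c(u)\ll1$, and assume that $t_u$ is invariant under $G'^F$. We show:

(a) *For $A\in\operatorname{supp}u$, the set $SS(A)$ is stable under $G'$, and its elements annihilate the vector fields defined by the Lie algebra of $G'$.*

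The constant sheaf on $G'$ is a direct summand of that on $G$ or $H$, so it has bounded complexity. The elements $a^*u$ and $pr_2^*u$ thus have bounded complexity. They have the same function, so they are equal by 2.2(d).

For simple $A$, both $a^*A$ and $pr_2^*A$ are shifts of simple perverse sheaves, and both restrict to $A$ on $\{1\}\times G$. It follows that $a^*A\cong pr_2^*A$ for every $A\in\operatorname{supp}u$. The maps $a$ and $pr_2$ are smooth. Comparing the two singular supports by 2.3(b), we obtain (a).

**5.3.** The existence of $b_\chi$ is 4.4, and its uniqueness follows from 2.2(d). The cone $V(\chi)$ is stable under $\mathrm{Ad}^*(G^0)$ by 5.2. Thus 1.3(a) holds.

Set $\epsilon_\chi=\chi(1)|G^F|^{-1}b_\chi$. Its function is a self-adjoint central idempotent whose value at $1$ is $\chi(1)^2/|G^F|$. By 5.1(a),
$$\chi(1)^2\asymp q^{\dim V(\chi)}.$$
This is 1.3(b).

Let $g\in G^F$ and $A\in\operatorname{supp}b_\chi$. In the left trivialization, the differential of $h\mapsto hgh^{-1}$ at $1$ is $\mathrm{Ad}(g^{-1})-1$. By 5.2 we therefore have $SS(A)\cap T^*_gG\subset V(\chi)^g$. Now 2.5 and 2.3(a) give
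$$t_A(g)\ll q^{(\dim V(\chi)^g-\dim G)/2}.$$
Also $|b_\chi|\ll\|\chi\|=|G^F|^{1/2}\ll q^{\dim G/2}$. Summing over $A$ we obtain 1.3(c).

**5.4.** Let $H,\tau,m$ be as in 1.3(d). Define $\epsilon_\tau\in\mathcal K(H)\subset\mathcal K(G)$ as in 5.3, and set $u=\epsilon_\chi*\epsilon_\tau$. Then $c(u)\ll1$ and $V(u)=V(\chi,\tau)$.

The function $t_u$ is a product of two commuting self-adjoint idempotents, and
$$|G^F|\,t_u(1)=\chi(1)\tau(1)\,|H^F|^{-1}\sum_{h\in H^F}\chi(h^{-1})\tau(h)=\chi(1)\tau(1)m.$$
By 5.1(a) this number is $\asymp q^{\dim V(\chi,\tau)}$. Applying 1.3(b) to $\chi$ and to $\tau$, we obtain $m\asymp q^\mu$.

If $\tau=1$, then $t_u$ is invariant under right translation by $H^F$. By 5.2, $V(u)$ then annihilates the Lie algebra of $H$.

It remains to bound $\dim\mathrm{Ad}^*(G)V(u)$. Let $v\in\mathcal K(X\times X^2)$ be the extension by zero of the inverse image of $u$ under
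$$G\times G^0\times G^0\to G,\qquad(x,y,z)\mapsto y^{-1}xz.$$
This map is smooth with connected fibres. So $\operatorname{supp}v$ consists of the shifted inverse images of the elements of $\operatorname{supp}u$. Right translations act on $\mathfrak g^*$ through the coadjoint action, and the argument for 5.1(b) gives
$$d(v)=\dim\mathrm{Ad}^*(G^0)V(u)=\dim\mathrm{Ad}^*(G)V(u).$$

Every column of $t_v$ lies in the two-sided ideal generated by $t_{\epsilon_\chi}$. The orthogonal projector onto this ideal is given by $P_{\epsilon_\chi}$. By 1.5(b) and 5.1(b),
$$d(v)\le d(P_{\epsilon_\chi})=\dim V(\chi).$$
This completes the proof of Theorem 1.3.
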